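\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EQ}{\mathbb E_{\mathbb Q}}
\newcommand{\Pot}{\mathrm{Pot}_N}
\newcommand{\Bulk}{\mathcal B_N}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\title[Tightness for the maximum of the 2D Coulomb gas potential]{Tightness and Gumbel limit points for the maximum of the two-dimensional Coulomb gas potential}
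\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At every inverse temperature $\beta>0$, we show that the maximum over the whole plane of the potential of a two-dimensional Coulomb gas equals $\beta^{-1/2}(\log N-\frac34\log\log N)$ up to a tight error. We find the order of the right tail of this error and prove that its limit points are randomly shifted Gumbel laws. The main tool is an approximate Gaussian integration by parts formula at the microscopic scale.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting and main results}

\subsubsection*{The model}
Fix $\beta>0$. Under $\P$, the points $x_1,\dots,x_N\in\R^2$ have density proportional to
\[
\prod_{i<j}|x_i-x_j|^\beta\,\exp\Big(-\beta N\sum_{i}V(x_i)\Big).
\]
The function $V$ is smooth, with $\liminf_{|x|\to\infty}V(x)/\log|x|>1$. Let $\mu$ be its equilibrium measure and $\Sigma$ the support of $\mu$. For a suitable constant $c_V$, the function $\zeta_V:=V-\log*\mu-c_V$ is nonnegative and vanishes on $\Sigma$. We assume the usual regular situation:
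\begin{itemize}
\item $\Sigma$ is the closure of a connected open set with smooth boundary;
\item $\Delta V>0$ on $\Sigma$, and $\zeta_V>0$ outside $\Sigma$.
\end{itemize}
Then $\mu=\frac1{2\pi}\Delta V\one_\Sigma$. The basic example is $V(x)=|x|^2/2$, for which $\Sigma$ is the unit disk. We study the potential
\[
\Pot(z):=\sum_{i=1}^N\log|z-x_i|-N\int\log|z-x|\dd\mu(x).
\]

\subsubsection*{Main results}
Let $\cD$ be either the whole plane or a closed disk whose interior meets $\Sigma$. Set
\[
m_N:=\log N-\tfrac34\log\log N,\qquad M_N:=\sqrt\beta\,\sup_{\cD}\Pot-m_N .
\]

\begin{theorem}[Tightness and right tail]\label{th:tight}
There are $c,C>0$, depending on $\beta,V,\cD$, such that $\E|M_N|\le C$ for all large $N$. In particular $(M_N)$ is tight. Moreover, for all large $N$,
\begin{equation}\label{eq:UB}
\P(M_N>y)\le Cye^{-2y}\quad\text{for all }y\ge1,
\end{equation}
and $\liminf_{N\to\infty}\P(M_N>y)\ge cye^{-2y}$ for every $y\ge1$.
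\end{theorem}

\begin{theorem}[Limit points]\label{th:gumbel}
If $M_N$ converges in law to $M$ along a subsequence, then there is a random variable $Z\in(0,\infty)$ such that
\[
\P(M\le y)=\E\exp(-Ze^{-2y}),\qquad y\in\R .
\]
It satisfies $\E\min(Z,t)\asymp\log t$ for $t\ge e^2$.
\end{theorem}

As a byproduct, Corollary~\ref{cor:laplace} gives the joint exponential moments of the microscopically regularized potential in the bulk, up to bounded factors.

\subsection{Connections with the literature}

\subsubsection*{The leading order}
Lambert, Lebl\'e and Zeitouni \cite{LLZ} proved that $\max_\cD\Pot/\log N\to\beta^{-1/2}$ in probability, for quadratic $V$ and disks $\cD$ inside the droplet. They left open the $\log\log N$ correction and the maximum over the whole disk or plane. Theorem~\ref{th:tight} settles both questions. Peilen \cite{Pei} extended their law of large numbers to general potentials.

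\subsubsection*{Non-Hermitian matrices}
For $\beta=2$ and quadratic $V$, the field $\Pot$ is the centered log-characteristic polynomial of a Ginibre matrix. The leading order of its maximum is due to Lambert \cite{Lam}, who also predicted the finer behavior. Cipolloni and Landon \cite{CL1} obtained the leading order for i.i.d.\ matrices. Convergence to Gaussian multiplicative chaos is proved for normal matrices in \cite{BDHK} and for i.i.d.\ matrices in \cite{CL2}; the critical case is treated in the preprint \cite{CFG}. To our knowledge, the second-order term of the maximum is new even for the Ginibre ensemble.

\subsubsection*{Gaussian fields and one-dimensional analogues}
The theorems agree with the picture for log-correlated Gaussian fields \cite{DRZ} and with the Fyodorov--Hiary--Keating conjecture \cite{FHK}. For the circular $\beta$-ensemble, tightness is proved in \cite{CMN} and convergence in law in \cite{PZ}. These works use a recursion with independent coefficients, which has no known analogue in the plane.

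\subsection{Comments on the strategy}
Fluctuations of the Coulomb gas are usually analyzed through transports or loop equations \cite{LS,BBNY,Ser}. These produce an ``anisotropy'' term whose direct bound is of order one on each of $\log N$ scales. In \cite{LLZ} it is controlled by the local laws of \cite{AS} and the free energy expansions of \cite{Ser}.

We keep the transport but use neither of these inputs. Instead, we transport a unit of charge from $z$ to $w$ and then let one particle jump back. The two moves nearly cancel at the level of the potential. Jensen's inequality then bounds the anisotropy, summed over all scales, by a constant. The argument survives when the measure is reweighted by any log-Lipschitz function of the field, and this removes the need for barrier estimates.

Several ingredients are borrowed. Resampling one particle and applying the maximum principle goes back to Ameur \cite{Ame} and Ameur--Romero \cite{AR}, and is close to Thoma's method \cite{Tho}. Subharmonicity is used to regularize the maximum as in \cite{LLZ}. The interpolation is the classical one of Slepian and Kahane. Perturbing a field by independent noise to study its near-maxima is an idea found in \cite{BL,DRZ}. Section~\ref{sec:limit} uses identities of Ghirlanda--Guerra type \cite{GG}, as Arguin and Zindy \cite{AZ} did for Gaussian fields. Apart from classical facts, the only result we import is Proposition~\ref{prop:DRZ}, from \cite{DRZ}.

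\subsection{Sketch of the proof}
Section~\ref{sec:prelim} states local laws for reweighted measures and the integration by parts formula; both are proved in the appendix. In Section~\ref{sec:UB}, the formula shows that the soft maxima of the potential and of a Gaussian field agree up to a bounded shift. This gives the upper bound, since a thin layer along the boundary is negligible. In Section~\ref{sec:LB}, two soft maxima at different temperatures give the lower bound. In Section~\ref{sec:limit}, the formula yields a recursion that identifies the form of the limit points.

\subsection{Open problems}
We do not prove that $M_N$ converges in law along the full sequence. By Theorem~\ref{th:gumbel}, what is missing is uniqueness of the law of $Z$. One expects $Z$ to be the mass of a critical chaos, weighted by a factor determined by the microscopic point process. Our bounded errors do not identify this factor, and uniqueness of the microscopic limit is not known for general $\beta$.

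\subsection{Notation}
We identify $\R^2$ with $\mathbb C$, write $B(z,r)$ for closed disks, and use the same symbol for a measure and its density. Constants $c,C$ may depend on $\beta,V,\cD$ and on the parameters $\rho,K,\gamma$ below. They never depend on $N$, on the choice of points, or on the weight $F$. We always take $N$ large in terms of the same data. We write $\partial_\psi$ for the derivative at $t=0$ when each $x_i$ is replaced by $x_i+t\psi(x_i)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Re-writing the energy and the potential}
We dilate the configuration by $R:=\sqrt N$ and still call it $X=(x_1,\dots,x_N)$. Set $n:=\log R$ and
\[
\Sigma_N:=R\Sigma,\quad \mu_N(x):=\mu(x/R),\quad \zeta(x):=N\zeta_V(x/R),\quad
\sigma:=\sum_i\delta_{x_i}-\mu_N,\quad P:=\log*\sigma .
\]
Then $P(Rz)=\Pot(z)$, and $X$ has density proportional to $e^{-\beta H}$, where
\[
H(X):=-\frac12\iint_{x\ne y}\log|x-y|\dd\sigma(x)\dd\sigma(y)+\sum_i\zeta(x_i).
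\]
Let $P^{(i)}:=P-\log|\cdot-x_i|$. The point $x_i$ enters $H$ only through $\zeta(x_i)-P^{(i)}(x_i)$.

The function $\zeta_V$ is $C^{1,1}$ and smooth up to $\partial\Sigma$ from outside. At small distance $t$ from $\Sigma$, with $\mathbf n$ the outer normal, it follows that
\begin{equation}\label{eq:zeta}
\zeta_V\asymp t^2,\qquad\nabla\zeta_V=t\,\Delta V\,\mathbf n+O(t^2).
\end{equation}
Hence $\zeta(x)\ge cN\log(1+\dist(x,\Sigma_N)^2/N)$ everywhere.

Outside $\Sigma_N$, both $P$ and $P^{(i)}$ are subharmonic and bounded above. Their suprema there are therefore at most their maxima on $\partial\Sigma_N$. Also $\Delta P\ge-C$ everywhere. So for every radial probability measure $\nu$ on $B(0,r)$,
\begin{equation}\label{eq:sub}
P\le\nu*P+Cr^2,\qquad P^{(i)}\le\nu*P^{(i)}+Cr^2,
\end{equation}
where $C$ depends only on $V$.

Fix a smooth radial probability density $\rho$ supported in $B(0,1)$, and put $\rho_r:=r^{-2}\rho(\cdot/r)$. Define
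\[
\ell:=\rho*\log,\qquad \ell_z:=\ell(\cdot-z),\qquad u:=\rho*P,\qquad h:=\sqrt\beta\,u .
\]
We have $\ell(x)=\log(1+|x|)+O(1)$, hence $\|\ell_x-\ell_y\|_\infty\le C+\log(1+|x-y|)$. Finally set
\[
\omega(z,r):=1+\osc_{B(z,r)}u,\qquad \Omega_z:=\sup_{r\ge1}r^{-1/3}\omega(z,r),\qquad D_z:=\min_i|x_i-z| .
\]

\begin{lemma}\label{lem:test}
For $z\in\R^2$ and $r\ge1$ there is a number $b$ such that $\int_{B(x,1)}|P-b|\le C\omega(z,r+3)$ for all $x\in B(z,r)$. Consequently, if $\chi\in C^2$ is supported in $B(z,r)$,
\[
\Big|\int\chi\dd\sigma\Big|\le Cr^2\|\Delta\chi\|_\infty\,\omega(z,r+3).
\]
The disk $B(z,r)$ contains at most $C(r^2+\omega(z,2r+3))$ particles, and $\int_{B(x,1)}|P|\le C(1+\|u\|_\infty)$ for all $x$.
\end{lemma}
\begin{proof}
Take $b=\max_{B(z,r+3)}u+C$, so that $P\le b$ on $B(z,r+3)$ by \eqref{eq:sub}. Then $\int_{B(x,1)}(b-P)\le\int_{B(x,2)}(b-u)$. The other claims follow, using $2\pi\int\chi\dd\sigma=\int(P-b)\Delta\chi$.
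\end{proof}

\subsection{Weighted measures and local laws}
Let
\[
\Sigma_N^r:=\{z:B(z,r)\subset\Sigma_N\},\qquad r_N:=(\log N)^4,\qquad \Bulk:=\Sigma_N^{r_N},\qquad U_N:=\Sigma_N+B(0,1).
\]
We call $\Bulk$ the bulk.

\begin{definition}
A \emph{$K$-admissible weight} is a $C^1$ map $F:C(U_N)\to(0,\infty)$ such that $|DF(v)[\xi]|\le KF(v)\|\xi\|_\infty$ for all $v,\xi$. It defines the probability measure $\Q:=F(h)\P/\E F(h)$.
\end{definition}

\begin{proposition}[Local laws]\label{prop:local}
For every $K$-admissible weight:
\begin{enumerate}
\item[(i)] $\Q\big(\|u\|_\infty+\max_i\zeta(x_i)>Ct\big)\le e^{-t}$ for all $t\ge\log N$;
\item[(ii)] $\EQ[\Omega_z^2+D_z^2]\le C$ for all $z\in\Bulk$.
\end{enumerate}
\end{proposition}

\subsection{Approximate integration by parts}
Let $\Gamma_z(y):=n-\log(1+|z-y|)$. A centered Gaussian field with covariance $\Gamma$ would satisfy the next formula with no error.

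\begin{proposition}[Main estimate]\label{prop:IBP}
For every $K$-admissible weight and every $z\in\Bulk$,
\[
\big|\E[h(z)F(h)]-\E\,DF(h)[\Gamma_z]\big|\le C\,\E F(h).
\]
For every $z\in U_N$, the difference inside the absolute value is at most $C\log\log N\cdot\E F(h)$.
\end{proposition}

Propositions~\ref{prop:local} and~\ref{prop:IBP} are proved in Appendix~\ref{app}.

\begin{corollary}\label{cor:laplace}
If $\nu$ is a signed measure on $\Bulk$ of total variation at most $K$, then
\[
\log\E e^{\int h\dd\nu}=\frac12\iint\Gamma_z(y)\dd\nu(z)\dd\nu(y)+O(1).
\]
For $z\in U_N$ we have $\E e^{2h(z)}\le R^2(\log N)^C$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:IBP} with $F=e^{t\int h\dd\nu}$ to compute the derivative of $\log\E F$ in $t$, and integrate over $t\in[0,1]$. For the second claim do the same with $\nu=2\delta_z$.
\end{proof}

\begin{corollary}[Thin sets]\label{cor:thin}
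Fix $\kappa>0$. If $E\subset\Sigma_N$ and $E+B(0,1)$ has area at most $R^{2-\kappa}$, then for large $N$ and all $y\in\R$,
\[
\P\Big(\sqrt\beta\sup_EP>m_N+y\Big)\le R^{-\kappa/2}e^{-2y}.
\]
\end{corollary}
\begin{proof}
By \eqref{eq:sub} and Jensen's inequality, for every $\gamma>0$,
\begin{equation}\label{eq:soft}
e^{\gamma\sqrt\beta P(z)}\le C\int_{B(z,1)}e^{\gamma h}.
\end{equation}
So $\E\exp(2\sqrt\beta\sup_EP)\le R^{4-\kappa}(\log N)^C$. Now use Markov's inequality and $e^{2m_N}=R^4(\log N)^{-3/2}$.
\end{proof}

\section{Tightness: upper bound}\label{sec:UB}

For $\gamma>0$ and a measurable set $A\subset\Bulk$ of positive area, define the centered soft maximum
\[
S^A_\gamma(v):=\frac1\gamma\log\int_Ae^{\gamma v(z)}\dd z-m_N .
\]

\subsection{A Gaussian reference field}
The following is a special case of \cite[Proposition 1.1, Theorem 1.2, Lemma 2.2]{DRZ}.

\begin{proposition}\label{prop:DRZ}
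Let $\phi$ be a centered Gaussian field of constant variance on a box of side $L$ in $\Z^2$, with $|\E\phi_v\phi_{v'}-\log L+\log_+|v-v'||\le\alpha_0$. Let $\phi^*:=\max\phi-2\log L+\frac34\log\log L$. With constants depending only on $\alpha_0$, we have $|\E\phi^*|\le C$ and $\P(\phi^*>y)\le Cye^{-2y}$ for $y\ge1$. Moreover $\P(\phi^*>y)\ge cye^{-2y}$ for $y\ge1$ and $L$ large enough in terms of $y$.
\end{proposition}

Fix a smooth positive definite function $\mathsf c$ on $\R^2$, supported in the open unit disk, with $\mathsf c(0)=1$. Let $G$ be the centered Gaussian field, independent of $X$, with
\[
\E G_t(x)G_s(y)=\int_0^{t\wedge s}\mathsf c\big(e^a(x-y)\big)\dd a .
\]
Set $g(v):=G_n(v/R)$ for $v\in\Z^2$, and extend $g$ as a constant on each square $v+[0,1)^2$. Then $\E g(z)g(y)=\Gamma_z(y)+O(1)$ on $U_N$. Proposition~\ref{prop:DRZ} applies to $g$ on any box of side $L\asymp R$, and its centering is then $m_N+O(1)$.

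\begin{lemma}\label{lem:gauss}
There is $\gamma_0>2$ such that $\P(S_\gamma^A(g)>y)\le Cye^{-2y}$ for all $\gamma\ge\gamma_0$, $A\subset\Bulk$ and $y\ge1$.
\end{lemma}
\begin{proof}
Take a lattice box of side $L\asymp R$ whose unit squares cover $\Sigma_N$. For $k\ge1$, let $N_k$ count its points with $g(v)>m_N+y-k$. The variables $G_{n+k\log2}(v/R)-g(v)$ are independent $\mathcal N(0,k\log2)$ variables, independent of $g$. Each exceeds $4k$ with probability at least $e^{-bk}$, for an absolute constant $b>1$.

On $\{N_k\ge e^{bk}\}$, therefore, some $G_{n+k\log2}(v/R)$ exceeds $m_N+y+3k$ with conditional probability at least $1/2$. Apply Proposition~\ref{prop:DRZ} to $v\mapsto G_{n+k\log2}(v/(2^kR))$ on a box of side $2^kL$. The centering is at most $m_N+2k+C$, so
\[
\P(N_k\ge e^{bk})\le C(y+k)e^{-2(y+k)} .
\]
Outside an event of probability $Cye^{-2y}$, we thus have $\max g\le m_N+y$ and $N_k<e^{bk}$ for all $k$. In that case $\sum_ve^{\gamma(g(v)-m_N-y)}\le\sum_ke^{bk-\gamma(k-1)}\le C$ for $\gamma\ge\gamma_0:=b+1$.
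\end{proof}

\subsection{Interpolation}

\begin{proposition}\label{prop:compare}
For each $\gamma>0$ there is $C$ such that, for all $A\subset\Bulk$ and all $\Phi\in C^2(\R)$ with $0<\Phi'\le1$ and $|\Phi''|\le3\Phi'$,
\[
\E\Phi\big(S^A_\gamma(g)-C\big)\le\E\Phi\big(S^A_\gamma(h)\big)\le\E\Phi\big(S^A_\gamma(g)+C\big).
\]
\end{proposition}
\begin{proof}
Write $S=S_\gamma^A$ and $h_\theta=\cos\theta\,g+\sin\theta\,h$. Fix $b\in\R$ and set
\[
F_z(v):=\Phi'(S(v)+b\theta)\,\frac{e^{\gamma v(z)}}{\int_Ae^{\gamma v}} .
\]
Then $|DF_z[\xi]|\le(3+2\gamma)F_z\|\xi\|_\infty$, and
\[
\frac{\mathrm d}{\mathrm d\theta}\E\Phi(S(h_\theta)+b\theta)=\int_A\E\big[F_z(h_\theta)\big(\cos\theta\,h(z)-\sin\theta\,g(z)+b\big)\big]\dd z .
\]
Apply Proposition~\ref{prop:IBP} conditionally on $g$, and Gaussian integration by parts conditionally on $h$. This gives
\begin{align*}
\E[F_z(h_\theta)h(z)]&=\sin\theta\,\E\,DF_z(h_\theta)[\Gamma_z]+O(\E F_z(h_\theta)),\\
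\E[F_z(h_\theta)g(z)]&=\cos\theta\,\E\,DF_z(h_\theta)[\Gamma_z]+O(\E F_z(h_\theta)).
\end{align*}
The main terms cancel, so the derivative has the sign of $b$ once $|b|$ exceeds a constant. Integrate over $\theta\in[0,\pi/2]$ and translate $\Phi$.
\end{proof}

\subsection{Proof of the upper bound}
Let $\Phi_y(s):=(1+e^{-3(s-y)})^{-1}$. Since $\one_{s>y}\le2\Phi_y(s)$, Proposition~\ref{prop:compare} and Lemma~\ref{lem:gauss} give
\begin{equation}\label{eq:Stail}
\P(S_\gamma^A(h)>y)\le2\,\E\Phi_y(S_\gamma^A(g)+C)\le Cye^{-2y},\qquad \gamma\ge\gamma_0,\ y\ge1 .
\end{equation}
By \eqref{eq:soft}, we have $\sqrt\beta P\le m_N+S^{\Bulk}_{\gamma_0}(h)+C$ on $\Sigma_N^{r_N+1}$. Corollary~\ref{cor:thin} applies to the rest of $\Sigma_N$ with $\kappa=1/2$. The maximum principle handles the complement of $\Sigma_N$. This proves \eqref{eq:UB}.

\section{Tightness: lower bound}\label{sec:LB}

Let $A\subset\Bulk$ contain a square of side $\asymp R$ and satisfy $A+B(0,1)\subset R\cD$. Fix $\gamma\ge\gamma_0$ and write $S_\gamma=S_\gamma^A(h)$. Since $u$ is an average of $P$, and $\int_Ae^{2\gamma h}\le e^{\gamma\sup_Ah}\int_Ae^{\gamma h}$, we have
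\begin{equation}\label{eq:two}
M_N\ge\sup_Ah-m_N\ge2S_{2\gamma}-S_\gamma .
\end{equation}
Also $S_\gamma^A(g)+m_N$ is at least the maximum of $g$ on a lattice box of side $\asymp R$. Propositions~\ref{prop:DRZ} and~\ref{prop:compare}, with $\Phi(s)=s$, give $\E S_\gamma\ge-C$. Together with \eqref{eq:Stail}, this yields
\begin{equation}\label{eq:SL1}
\E|S_\gamma|\le C\qquad(\gamma\ge\gamma_0).
\end{equation}
Now \eqref{eq:UB} and \eqref{eq:two} imply $\E|M_N|\le C$.

It remains to bound the right tail from below. Fix $y\ge1$ and take $N$ large. The same two propositions give $\E\Phi_y(S_{2\gamma})\ge c_1ye^{-2y}$. By \eqref{eq:Stail}, for $a>0$,
\[
\E[\Phi_y(S_{2\gamma});\,S_{2\gamma}\le y-a]\le\int_{-\infty}^{y-a}3e^{3(s-y)}\,Cye^{-2s}\dd s\le Ce^{-a}ye^{-2y}.
\]
So $\P(S_{2\gamma}>y-a)\ge\frac{c_1}2ye^{-2y}$ for a large constant $a$. For a large constant $b$, \eqref{eq:Stail} gives $\P(S_\gamma>y+b)\le\frac{c_1}4ye^{-2y}$. By \eqref{eq:two}, we get $\P(M_N>y-2a-b)\ge\frac{c_1}4ye^{-2y}$. Replacing $y$ by $y+2a+b$ completes the proof of Theorem~\ref{th:tight}.\qed

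\section{Limit points}\label{sec:limit}

Let $A$ be the set of $z\in\Sigma_N^{2R^{3/4}}$ with $B(z,1)\subset R\cD$. Fix $\gamma\ge\gamma_0$ and set
\[
\alpha:=2/\gamma,\qquad\lambda(\mathrm dz):=\one_A\,e^{\gamma(h(z)-m_N)}\dd z,\qquad W:=\lambda(A)=e^{\gamma S_\gamma}.
\]
By \eqref{eq:SL1}, $\log W$ is tight. We write $\langle\cdot\rangle$ for the average over independent points $z,z'$ of law $\lambda/W$.

\subsection{Geometry of the high points}
For $0<a\le3/4$, define
\[
\delta(z,z'):=\frac{\log(1+|z-z'|)}n,\qquad\xi_a:=\Big(1-\frac\delta a\Big)_+,\qquad Y_a:=\frac{h-\rho_{R^a}*h}{an}.
\]
For $z\in A$, the disk $B(z,R^a)$ lies in the bulk, and
\[
\Gamma_z-\int\rho_{R^a}(x-z)\Gamma_x\dd x=an\,\xi_a(z,\cdot)+O(1).
\]
So Proposition~\ref{prop:IBP} gives, for fixed $a$ and admissible $F$,
\begin{equation}\label{eq:GG}
\E[Y_a(z)F(h)]=\E\,DF(h)[\xi_a(z,\cdot)]+O(\E F(h)/n).
\end{equation}

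\begin{lemma}\label{lem:gap}
For fixed $a\in(0,3/4]$ and $\eps\in(0,1/4)$, we have $\E\langle|Y_a(z)-2|\rangle\to0$ and $\E\langle\one_{\eps\le\delta\le2/3}\rangle\to0$.
\end{lemma}
\begin{proof}
Corollary~\ref{cor:laplace} gives $\E e^{2h(z)+tan(Y_a(z)-2)}\le CR^2e^{t^2an/2}$ for $|t|\le1$. Taking $t=\pm\eps$, we get
\[
\E\int_Ae^{2(h-m_N)}\one_{|Y_a-2|>\eps}\le C(\log N)^{3/2}R^{-a\eps^2/2}\to0 .
\]
Since $\sup_Ah-m_N\le M_N$, and $M_N$ and $\log W$ are tight, $\langle\one_{|Y_a-2|>\eps}\rangle\to0$ in probability. By Proposition~\ref{prop:local}(i), $\|Y_a\|_\infty$ is bounded in $L^2(\P)$. The first claim follows.

Next apply \eqref{eq:GG} to $F=e^{\gamma h(z)}/\int_Ae^{\gamma h}$ and integrate over $z\in A$. This gives $\gamma\,\E\langle1-\xi_a\rangle\to2$ for every $a$. Hence $\E\langle\xi_{3/4}-\xi_\eps\rangle\to0$. The integrand is nonnegative, and it is at least $1/9$ when $\eps\le\delta\le2/3$.
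\end{proof}

\subsection{Complete monotonicity}

\begin{proposition}\label{prop:stable}
Every subsequence has a further subsequence along which $\E e^{-tW}\to\E e^{-t^\alpha Z'}$ for all $t>0$, for some random variable $Z'\ge0$.
\end{proposition}
\begin{proof}
Let $\mathcal S_k$ be the set of $(z_1,\dots,z_k)\in A^k$ with $\delta(z_i,z_j)>1/2$ for all $i\ne j$. Put $W_k:=\lambda^{\otimes k}(\mathcal S_k)\le W^k$ and $W_0:=1$. Note that $W_1=W$.

Fix $k\ge1$, $t>0$ and $b\ge k+1$, and let $\Psi(w):=(1+tw/b)^{-b}$. The weight $F=\Psi(W)\prod_{i\le k}e^{\gamma(h(z_i)-m_N)}$ is $\gamma(k+b)$-admissible. Apply \eqref{eq:GG} at $z_1$ with $a=1/2$, and integrate over $\mathcal S_k$. On this set $\sum_i\xi_{1/2}(z_1,z_i)=1$. Using Lemma~\ref{lem:gap} and the boundedness of $w^k\Psi(w)$, we obtain
\[
(\alpha-1)\E[W_k\Psi(W)]=\E\Big[\Psi'(W)\int_{\mathcal S_k\times A}\xi_{1/2}(z_1,z')\dd\lambda^{\otimes(k+1)}\Big]+o(1).
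\]
By symmetry, we may replace the integrand by $\frac1k\sum_i\xi_{1/2}(z_i,z')$.

Suppose that no $\delta(z_i,z')$ lies in $[\eps,2/3]$. By the triangle inequality, at most one of them is below $\eps$. So the sum is within $2\eps$ of the indicator of $\{\min_i\delta(z_i,z')\le1/2\}$, and this indicator integrates to $WW_k-W_{k+1}$. Since $w^{k+1}\Psi'(w)$ is bounded, Lemma~\ref{lem:gap} gives
\[
k(1-\alpha)\E[W_k\Psi(W)]=-\E[\Psi'(W)(WW_k-W_{k+1})]+o(1).
\]

Pass to a subsequence along which $(W_k)_{k\ge0}$ converges in law, and keep the same names for the limit. The identity then holds with no error. Let $b\to\infty$, by dominated convergence. The functions $L_k(t):=\E[W_ke^{-tW}]$ satisfy
\[
k(1-\alpha)L_k=-t(L_k'+L_{k+1}),
\]
and this also holds trivially for $k=0$. Define $\varphi_k\ge0$ by $\varphi_k(t^\alpha)=(\alpha t^{\alpha-1})^{-k}L_k(t)$. The recursion says exactly that $\varphi_k'=-\varphi_{k+1}$. So $\varphi_0$ is completely monotone, with $\varphi_0(0+)=1$. By Bernstein's theorem it is the Laplace transform of some $Z'\ge0$.
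\end{proof}

\subsection{Proof of Theorem~\ref{th:gumbel}}
Take $\rho$ supported in $B(0,\eps)$. The bound $\gamma S_\gamma\le(\gamma-\gamma_0)M_N+\gamma_0S_{\gamma_0}$ gives
\[
S_\gamma-M_N\le\frac{\gamma_0}\gamma(S_{\gamma_0}-M_N).
\]
For the reverse bound, apply Corollary~\ref{cor:thin} to the points of $\Sigma_N$ within $3R^{3/4}$ of $\partial\Sigma_N\cup\partial(R\cD)$. Combine it with the maximum principle and the tightness of $M_N$. With probability tending to one, $\sup_{R\cD}P$ is then attained at a point $z$ with $B(z,1)\subset A$. By \eqref{eq:sub} and Jensen's inequality on $B(z,\eps)$,
\[
M_N-S_\gamma\le C\eps^2+\gamma^{-1}\log\frac1{\pi\eps^2},
\]
where $C$ does not depend on $\rho$ or $\gamma$.

Let $\mathcal G$ be an independent standard Gumbel variable. Given $j\ge1$, we can choose first $\eps$ and then $\gamma$ so that
\[
\limsup_N\P\big(|S_\gamma+\mathcal G/\gamma-M_N|>1/j\big)\le1/j .
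\]
Now $\P(S_\gamma+\mathcal G/\gamma\le y)=\E\exp(-e^{-\gamma y}W)$. By Proposition~\ref{prop:stable}, along a further subsequence this tends to $\E\exp(-Z_je^{-2y})$ for some $Z_j\ge0$. Hence, as $j\to\infty$,
\[
\E e^{-sZ_j}\to\P(M\le-\tfrac12\log s)
\]
for all but countably many $s>0$. The limit tends to $1$ as $s\to0$ and to $0$ as $s\to\infty$. By the continuity theorem, it is the Laplace transform of some $Z\in(0,\infty)$. Finally, the estimate on $\E\min(Z,t)$ follows from the tail bounds of Theorem~\ref{th:tight} with $t=e^{2y}$, since $1-e^{-x}\asymp\min(x,1)$.\qed

\appendix
\section{Auxiliary proofs}\label{app}

\subsection{Proof of Proposition~\ref{prop:local}}

\subsubsection*{1. Resampling one particle}
Let $\Q_i$ be the conditional law of $x_i$ given the other points. Its density is proportional to $e^{\beta(P^{(i)}-\zeta)}F$. Moving $x_i$ from $x$ to $y$ adds $\ell_y-\ell_x$ to $u$, so it changes $F$ by a factor at most $C(2+|x-y|)^C$.

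Let $y\in\Sigma_N$ be any function of the other points. On $B(y,1)$ we have $\zeta\le C$. By \eqref{eq:sub} and Jensen's inequality, $\int_{B(y,1)}e^{\beta P^{(i)}}\ge ce^{\beta P^{(i)}(y)}$. Therefore
\begin{equation}\label{eq:one}
\Q_i(\mathrm dx)\le C(2+|x-y|)^C\,e^{\beta(P^{(i)}(x)-\zeta(x)-P^{(i)}(y))}\,\Q_i(B(y,1))\dd x .
\end{equation}
We also need a deterministic fact. Suppose that $P\le M$ on $B(x_i,2)$ and $P^{(i)}(x_i)\ge M-s$, with $s\ge1$. Then \eqref{eq:sub} gives
\begin{equation}\label{eq:near}
M-u\le\|\rho\|_\infty\int_{B(x_i,2)}(M-P)\le Cs\qquad\text{on }B(x_i,1).
\end{equation}

\subsubsection*{2. The global bound}
In \eqref{eq:one}, take $y\in\Sigma_N$ to be a global maximizer of $P^{(i)}$. The quantity $\sup P^{(i)}-P^{(i)}+\zeta$ is at least $\zeta$, and $\int(R+|x|)^Ce^{-\beta\zeta/2}\le N^C$. So outside an event of probability $N^Ce^{-\beta t/2}$,
\[
\sup P^{(i)}-P^{(i)}(x_i)+\zeta(x_i)\le t\qquad\text{for all }i.
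\]
Assume this holds, with $t\ge\log N$. Let $M:=\sup P\ge0$, attained at $y_*\in\Sigma_N$. Since $\zeta(x_i)\le t$, we have $\log|y_*-x_i|\le Ct$. Hence $P^{(i)}(x_i)\ge P^{(i)}(y_*)-t\ge M-Ct$.

By \eqref{eq:near}, $u\ge M-Ct$ on $\bigcup_iB(x_i,1)$. Outside this union, $u$ is bounded and superharmonic. By the minimum principle, $M-Ct\le u\le M$ everywhere. Since $u\to0$ at infinity, $M\le Ct$. Replacing $t$ by a large multiple of $t$ proves (i).

\subsubsection*{3. One step down in scale}
Let $c_0:=\frac\pi2\min_\Sigma\mu$. We claim that if $r\ge2$, $t\ge\log(2r)$ and $B(z,8r)\subset\Sigma_N$, then
\begin{equation}\label{eq:step}
\Q\big(\omega(z,8r)\le c_0r^2,\ \omega(z,r)>C_1t\big)\le e^{-t}.
\end{equation}
Suppose $\omega(z,8r)\le c_0r^2$. Lemma~\ref{lem:test}, applied to a cutoff supported in $B(z,6r)$, shows that $B(z,5r)$ contains at most $C_0r^2$ particles.

Call $i$ \emph{bad} if $x_i\in B(z,3r)$ and $P^{(i)}(x_i)<\max_{B(z,4r)}P^{(i)}-t$. By \eqref{eq:one},
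\[
\Q_i(i\text{ is bad})\le Cr^Ce^{-\beta t}\,\Q_i(B(z,5r)).
\]
Multiply by the indicator that at most $C_0r^2$ of the other points lie in $B(z,5r)$, take expectations and sum over $i$. The probability that $\omega(z,8r)\le c_0r^2$ and some index is bad is at most $Cr^Ce^{-\beta t}(C_0r^2+1)$.

Now suppose also that no index is bad, and let $M:=\max_{B(z,4r)}P$. For $x_i\in B(z,3r)$ we have $P^{(i)}(x_i)\ge M-\log(7r)-t$. So $u\ge M-Ct$ on $B(x_i,1)$, by \eqref{eq:near}.

Fix $x\in B(z,r)$. The function $u+c_0|\cdot-x|^2$ is superharmonic in $B(x,r)\setminus\bigcup_iB(x_i,1)$. On $\partial B(x,r)$ it is at least $\max_{B(z,8r)}u\ge M-C$. The minimum principle gives $u(x)\ge M-Ct$. As $u\le M$ on $B(z,r)$, we get $\omega(z,r)\le Ct$. Replacing $t$ by a large multiple proves \eqref{eq:step}.

\subsubsection*{4. Iteration}
Let $z\in\Bulk$ and $b\ge3$, and enlarge $C_1$ if necessary. With $\Q$-probability at least $1-Ce^{-b}$, both of the following hold:
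\begin{itemize}
\item $\omega(z,r)\le C_1br^{1/3}$ for all $r\ge r_N/8$, by (i);
\item the event in \eqref{eq:step}, with $t=br^{1/3}$, fails for every $r=8^k<r_N/8$, $k\ge1$.
\end{itemize}
The bound $\omega(z,r)\le C_1br^{1/3}$ then passes from $8r$ to $r$ as long as $2C_1br^{1/3}\le c_0r^2$. It thus holds down to a scale of order $b^{3/5}$. By monotonicity of $\omega$ in $r$, we get $\Omega_z\le Cb^{6/5}$. Hence $\EQ\Omega_z^2\le C$.

Let $C_2:=2+2\operatorname{diam}\Sigma$. If $2\le r\le C_2R$ and $D_z>r$, Lemma~\ref{lem:test} applied to a cutoff in $B(z,r)$ gives $r^2\le C\Omega_zr^{1/3}$. So $\min(D_z,C_2R)\le C\Omega_z$. For $r\ge C_2R$, (i) and the lower bound on $\zeta$ give $\Q(D_z>r)\le(1+r^2/4N)^{-cN}$. Thus $\EQ D_z^2\le C$.\qed

\subsection{Transporting a unit of charge}
For a vector field $\psi$, let $a_\psi(x,y):=(\psi(x)-\psi(y))/(x-y)$, a quotient of complex numbers. If $\psi$ is smooth and compactly supported, expanding $\sigma$ gives
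\begin{equation}\label{eq:var}
\partial_\psi H=-\frac12\iint_{x\ne y}\re a_\psi\dd\sigma\dd\sigma+\int\log*\dv(\mu_N\psi)\dd\sigma+\sum_i\psi\cdot\nabla\zeta(x_i).
\end{equation}
Differentiating the change of variables $x_i\mapsto x_i+t\psi(x_i)$ at $t=0$ gives
\begin{equation}\label{eq:loop}
\EQ\Big[\beta\,\partial_\psi H-\sum_i\dv\psi(x_i)\Big]=\EQ\Big[\frac{DF(h)[\partial_\psi h]}{F(h)}\Big].
\end{equation}

\begin{lemma}\label{lem:transport}
Let $z,w\in\Bulk$, $\Omega:=\Omega_z+\Omega_w$ and $\Lambda:=\log(1+|z-w|)$. There are a smooth vector field $\psi$ supported in $\Sigma_N$ and a diffeomorphism $T$, both deterministic, with $|T-\mathrm{id}|+|\log\det DT|\le C$ and the following properties. For every configuration $X$, with $TX:=(Tx_i)_i$,
\begin{align}
\sum_i|\log\det DT(x_i)-\dv\psi(x_i)|&\le C\Omega,\label{eq:Ta}\\
\|u_{TX}-u-(\ell_w-\ell_z)\|_\infty+\|\partial_\psi u-(\ell_w-\ell_z)\|_\infty&\le C\Omega,\label{eq:Tb}\\
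|H(TX)-H(X)-\partial_\psi H-\Lambda|&\le C\Omega^2.\label{eq:Tc}
\end{align}
\end{lemma}

\begin{proof}
Let $d(x):=1+\min(|x-z|,|x-w|)$. For each $b>2$, the integral $\int d^{-b}$ is bounded uniformly in $z,w$.

\emph{1. Construction.} Since $\Sigma$ is smooth and connected, $z$ can be joined to a fixed point of $\Sigma_N$ by a path $(z_r)_{0\le r\le c_1R}$ with $|\dot z_r|\le C$ and $B(z_r,2r)\subset\Sigma_N$. Set
\[
\nu_r^z:=\rho_r(\cdot-z_r),\qquad v_r^z(x):=\dot z_r+(x-z_r)/r,
\]
so that $\partial_r\nu_r^z+\dv(\nu_r^zv_r^z)=0$. Do the same for $w$, with the same endpoint. Choose a constant $L$ so large that $f:=\nu_L^w-\nu_L^z$ satisfies $|f|\le\frac12\min_\Sigma\mu$. Define
\[
J:=\int_L^{c_1R}(\nu_r^zv_r^z-\nu_r^wv_r^w)\dd r .
\]
Then $\dv J=-f$, the support of $J$ lies in the interior of $\Sigma_N$, and $|\nabla^kJ|\le C_kd^{-1-k}$.

Let $\psi:=J/\mu_N$, and let $T=\mathrm{id}+\eta$ be the time-one map of Moser's flow, generated by $J/(\mu_N+tf)$. By the continuity equation, $T$ pushes $\mu_N$ forward to $\mu_N+f$. It preserves $\zeta$ and is uniformly bi-Lipschitz. Moreover,
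\begin{equation}\label{eq:eta}
|\nabla^k\psi|+|\nabla^k\eta|\le C_kd^{-1-k},\qquad|\nabla^k(\eta-\psi)|\le C_kd^{-3-k}.
\end{equation}
Where $d\le C$, these are the usual bounds for a flow. Elsewhere $f=0$. Rescaling $B(x,d(x)/2)$ to unit size makes the vector field $O(d^{-2})$ in every $C^k$, so the time-one map is the identity plus the field plus $O(d^{-4})$.

\emph{2. Integrating against $\sigma$.} Take a Whitney partition of unity $(\theta_j)$ for the $1$-Lipschitz function $d$. Thus $\theta_j$ is supported in $B(y_j,d(y_j)/2)$, these disks have bounded overlap, and $|\nabla^k\theta_j|\le Cd^{-k}$ for $k\le2$. Each disk lies in $B(z,2d(y_j))$ or in $B(w,2d(y_j))$. Write
\[
2\pi\int\chi\dd\sigma=\sum_j\int(P-b_j)\Delta(\theta_j\chi),
\]
with the numbers $b_j$ given by Lemma~\ref{lem:test}.

Let $\mathsf b\ge0$ be a function that varies by a bounded factor on each unit disk. If $|\nabla^k\chi|\le d^{2-k}\mathsf b$ for $k\le2$, we obtain
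\begin{equation}\label{eq:pair1}
\Big|\int\chi\dd\sigma\Big|\le C\Omega\int d^{1/3}\,\mathsf b .
\end{equation}
The same argument works in two variables. If $|\nabla_x^p\nabla_y^q\chi|\le d(x)^{2-p}d(y)^{2-q}\mathsf b(x,y)$ for $p,q\le2$, then
\begin{equation}\label{eq:pair2}
\Big|\iint\chi\dd\sigma\dd\sigma\Big|\le C\Omega^2\iint d(x)^{1/3}d(y)^{1/3}\,\mathsf b(x,y).
\end{equation}
Lemma~\ref{lem:test} also gives $|\sigma|(B(x,1))\le C\Omega d(x)^{1/3}$. This proves \eqref{eq:Ta}, whose summand is $O(d(x_i)^{-4})$.

\emph{3. The potential.} We have $\ell*f=\ell_w-\ell_z+O(1)$. The quantities $(u_{TX}-u-\ell*f)(y)$ and $(\partial_\psi u-\ell*f)(y)$ are the integrals against $\sigma(\mathrm dx)$ of
\[
\ell(y-Tx)-\ell(y-x)\qquad\text{and}\qquad-\psi(x)\cdot\nabla\ell(y-x),
\]
respectively. With $s:=1+|x-y|$, the $k$-th derivatives of these functions are $O(d^{-1}s^{-1}(d^{-1}+s^{-1})^k)$. By \eqref{eq:pair1}, both integrals are at most $C\Omega\int(d^{-8/3}+s^{-3})\dd x\le C\Omega$. This proves \eqref{eq:Tb}.

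\emph{4. The energy.} Let $\phi:=\log*f$. For the configuration $TX$, the measure $\sigma$ is replaced by $T_\#\sigma+f$. Expanding $H(TX)$ and subtracting \eqref{eq:var}, we get
\[
H(TX)-H(X)-\partial_\psi H=\frac12\iint_{x\ne y}\mathsf k\dd\sigma\dd\sigma-\int(\phi\circ T-\phi)\dd\sigma-\frac12\int\phi f,
\]
where $\mathsf k:=\re a_{\psi-\eta}+(\re a_\eta-\log|1+a_\eta|)$. The last term contributes $\Lambda+O(1)$. The middle one is $O(\Omega)$ by \eqref{eq:pair1}, since $|\nabla^k(\phi\circ T-\phi)|\le Cd^{-2-k}$.

Split $\mathsf k$ by a smooth cutoff into parts supported in $\{|x-y|\le1\}$ and $\{|x-y|\ge1/2\}$. On the first set $|\mathsf k|\le Cd(x)^{-4}$, which contributes at most $C\Omega^2\int d^{2/3-4}\le C\Omega^2$.

On the second set, let $d_+$ and $d_-$ be the larger and the smaller of $d(x),d(y)$. Put $s_x:=\min(s,d(x))$ and $s_y:=\min(s,d(y))$. If $|\nabla^k\xi|\le C_kd^{-b-k}$ with $b\in\{1,3\}$, then
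\[
|\nabla_x^p\nabla_y^qa_\xi|\le Cd_+^{-1}d_-^{-b}s_x^{-p}s_y^{-q}.
\]
To see this, use the mean value theorem when $|x-y|\le d_+/2$, and bound $\xi(x)$ and $\xi(y)$ separately otherwise.

The function $\re a-\log|1+a|$ vanishes to second order at $0$, and $c\le|1+a_\eta|\le C$. So by \eqref{eq:eta}, we may apply \eqref{eq:pair2} with $\mathsf b=Cd_+^{-1}d_-^{-3}s_x^{-2}s_y^{-2}$. The integrand in \eqref{eq:pair2} is $O(d(x)^{-10/3}s^{-4})$ when $|x-y|\le d_+/2$, and $O(d_+^{-8/3}d_-^{-14/3})$ otherwise. Its integral is therefore bounded, which proves \eqref{eq:Tc}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:IBP}}
Write $\mathsf G(\xi):=\EQ[DF(h)[\xi]/F(h)]$, so that $|\mathsf G(\xi)|\le K\|\xi\|_\infty$. We must compare $\EQ h(z)$ with $\mathsf G(\Gamma_z)$.

\subsubsection*{1. An entropy inequality}
Let $z\in U_N$ and $w\in\Bulk$, and let $T$ be a diffeomorphism. Sample $X$ from $\Q$, whose density we call $q$. Independently, sample $y$ with density $\rho(\cdot-z)$. Let $x_i$ be the particle nearest to $w$, and put $x':=Tx_i$. Let $X'$ be $TX$ with $x'$ replaced by $y$, and let $n'\ge1$ be the number of points of $X'$ in $B(z,1)$.

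With $\pi_w$ the probability density proportional to $(1+|\cdot-w|)^{-3}$, set
\[
\mathcal R:=\frac{q(X')}{q(X)}\cdot\frac{\pi_w(x_i)}{\rho(y-z)\,n'}\prod_{j\ne i}\det DT(x_j).
\]
For each value of $i$, change variables from $(X,y)$ to $(X',x_i)$ and drop the constraint that $x_i$ be nearest to $w$. This gives
\[
\E\mathcal R\le\sum_i\int q(X')\frac{\one_{B(z,1)}(x_i')}{n'}\dd X'\le1,\qquad\text{hence}\qquad\E\log\mathcal R\le0 .
\]
The jump changes the energy by
\[
H(X')-H(TX)=P_{TX}^{(i)}(x')-P_{TX}^{(i)}(y)+\zeta(y)-\zeta(x').
\]
Average over $y$, and use \eqref{eq:sub} at $x'$ together with $\zeta(y)\le C$. We get
\begin{equation}\label{eq:jump}
\E_y[H(X')]-H(TX)\le u_{TX}(x')-u_{TX}(z)+\ell(z-x')+C .
\end{equation}

\subsubsection*{2. Differences in the bulk}
Let $z\in\Bulk$, and take $\psi$ and $T$ from Lemma~\ref{lem:transport}. Put $\Xi:=(\Omega+D_w)^2$, so that $\EQ\Xi\le C$ by Proposition~\ref{prop:local}(ii). Since $|x'-w|\le D_w+C$, \eqref{eq:Tb} gives
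\[
u_{TX}(z)=u(z)+\Lambda+O(\Xi),\qquad u_{TX}(x')=u(w)-\Lambda+O(\Xi),\qquad\ell(z-x')=\Lambda+O(\Xi).
\]
When we add \eqref{eq:Tc} to \eqref{eq:jump}, the terms in $\Lambda$ cancel:
\[
\E_y[H(X')]-H(X)\le\partial_\psi H+u(w)-u(z)+C\Xi .
\]
The two moves also cancel in the potential:
\[
\|u_{X'}-u\|_\infty\le\|\ell_w-\ell_{x'}\|_\infty+\|\ell_y-\ell_z\|_\infty+C\Omega\le C\Xi .
\]
So $\log F$ changes by $O(\Xi)$. Moreover $n'\le C\Omega$, $\log\pi_w(x_i)\ge-C\Xi$ and $\rho\le C$. With \eqref{eq:Ta}, we obtain
\[
\E_y\log\mathcal R\ge\beta\big(u(z)-u(w)\big)-\Big(\beta\,\partial_\psi H-\sum_j\dv\psi(x_j)\Big)-C\Xi .
\]
Take expectations, and use \eqref{eq:loop} and \eqref{eq:Tb}. This gives $\EQ[h(z)-h(w)]\le\mathsf G(\ell_w-\ell_z)+C$. Exchanging $z$ and $w$, we conclude that
\begin{equation}\label{eq:diff}
\EQ[h(z)-h(w)]=\mathsf G(\ell_w-\ell_z)+O(1),\qquad z,w\in\Bulk .
\end{equation}

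\subsubsection*{3. One macroscopic average}
Let $\mathfrak g_0$ be a smooth function on $\R^2$ that vanishes on the bounded components of $\R^2\setminus\Sigma$ and equals, on the unbounded one, the Green function with pole at infinity. Let $\psi_0$ be a smooth compactly supported vector field equal to $\nabla\mathfrak g_0/\Delta V$ on $\Sigma$. Set
\[
\mathfrak g:=\mathfrak g_0(\cdot/R),\qquad\psi:=R^{-1}\psi_0(\cdot/R),\qquad\nu:=\frac1{2\pi}\Delta\mathfrak g .
\]
The signed measure $\nu$ has mass $1$ and is supported in $\Sigma_N$. We claim that
\begin{equation}\label{eq:anchor}
\EQ\int u\dd\nu=O(1).
\end{equation}
Since $\mathfrak g$ vanishes on $\partial\Sigma_N$, we have $2\pi\mu_N\psi=\nabla(\mathfrak g\one_{\Sigma_N})$. Also $\int\mathfrak g\dd\sigma=\int P\dd\nu$. So \eqref{eq:var} reads
\begin{equation}\label{eq:var2}
\partial_\psi H=\int P\dd\nu-\frac12\iint_{x\ne y}\re a_\psi\dd\sigma\dd\sigma+\sum_{x_i\notin\Sigma_N}(\psi\cdot\nabla\zeta-\mathfrak g)(x_i).
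\end{equation}
We show that every term other than $\int P\dd\nu$ has bounded expectation.

\emph{The left side.} We have $\sum_i|\dv\psi(x_i)|\le C$. Counting particles in dyadic disks by Lemma~\ref{lem:test},
\[
|\partial_\psi u(y)|\le\frac CR\sum_i\frac1{1+|y-x_i|}\le C\Big(1+\frac{\|u\|_\infty}R\Big).
\]
So $\EQ\partial_\psi H=O(1)$, by \eqref{eq:loop} and Proposition~\ref{prop:local}(i).

\emph{The sum.} By \eqref{eq:zeta}, the functions $\psi_0\cdot\nabla\zeta_V$ and $\mathfrak g_0$ agree to first order at $\partial\Sigma$. Hence each summand is $O(\zeta(x_i)/N)$. Test $\sigma$ against a cutoff supported in $\Sigma_N$ and equal to $1$ on $\Sigma_N^1$. By Lemma~\ref{lem:test}, there are at most $CR(1+\|u\|_\infty)$ summands. The expectation of the sum is thus $O((\log N)^2/R)$.

\emph{The double integral.} It is always $O(N)$. By Proposition~\ref{prop:local}(i), we may therefore assume that all particles are within $r_N$ of $\Sigma_N$. For the relevant pairs, $|\nabla_x^p\nabla_y^qa_\psi|\le CN^{-1}|x-y|^{-p-q}$.

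Decompose $a_\psi$ smoothly into pieces indexed by dyadic $r\in[1,CR]$ and by points $v\in r\Z^2$ within $r_N+Cr$ of $\Sigma_N$. The piece $(r,v)$ is supported where $x,y\in B(v,Cr)$ and, if $r>1$, where $|x-y|\asymp r$. It contributes at most $CN^{-1}\omega(v,Cr)^2$. This follows from Lemma~\ref{lem:test} in both variables, or by counting particles if $r=1$.

At scale $r$ there are $O(N/r^2)$ points $v\in\Bulk$. By Proposition~\ref{prop:local}(ii), their expected total contribution is $O(r^{2/3-2})$, which is summable over dyadic $r$. There are $O(Rr_N)$ other points at each scale, each contributing $O((\log N)^2/N)$ in expectation. Their total over all scales is $o(1)$.

Thus $\EQ\int P\dd\nu=O(1)$. Since $|\rho*\nu-\nu|\le CR^{-3}$, replacing $P$ by $u$ costs $O((1+\|u\|_\infty)/R)$. This proves \eqref{eq:anchor}.

\subsubsection*{4. Conclusion}
Let $z\in\Bulk$, and integrate \eqref{eq:diff} against $\nu(\mathrm dw)$. For $w\notin\Bulk$, both sides of \eqref{eq:diff} are $O(\log N)$, and these points carry $|\nu|$-mass $O(r_N/R)$. On $U_N$ we have $\int\ell_w\,\nu(\mathrm dw)=n+O(1)$ and $n-\ell_z=\Gamma_z+O(1)$. Together with \eqref{eq:anchor}, this gives $\EQ h(z)=\mathsf G(\Gamma_z)+O(1)$, which is the first claim.

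For $z\in U_N$, choose $w\in\Bulk$ with $|z-w|\le Cr_N$, and use Step~1 with $T=\mathrm{id}$. By Lemma~\ref{lem:test} and Proposition~\ref{prop:local}, the quantities $\ell(z-x_i)$, $\|u_{X'}-u\|_\infty$, $\log n'$, $-\log\pi_w(x_i)$ and $u(x_i)-u(w)$ all have expectation at most $C\log\log N$. So \eqref{eq:jump} and $\E\log\mathcal R\le0$ give
\[
\EQ[h(z)-h(w)]\le C\log\log N .
\]
Since $\|\Gamma_z-\Gamma_w\|_\infty\le C\log\log N$, the second claim follows from the first one at $w$.\qed

\begin{thebibliography}{BDHK}
\bibitem[Ame]{Ame} Y. Ameur, \emph{A localization theorem for the planar Coulomb gas in an external field}, arXiv:1907.00923.
\bibitem[AR]{AR} Y. Ameur, J. L. Romero, \emph{The planar low temperature Coulomb gas: separation and equidistribution}, arXiv:2010.10179.
\bibitem[AZ]{AZ} L.-P. Arguin, O. Zindy, \emph{Poisson--Dirichlet statistics for the extremes of a log-correlated Gaussian field}, Ann. Appl. Probab. 24 (2014).
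\bibitem[AS]{AS} S. Armstrong, S. Serfaty, \emph{Local laws and rigidity for Coulomb gases at any temperature}, Ann. Probab. 49 (2021).
\bibitem[BBNY]{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, \emph{The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem}, Adv. Theor. Math. Phys. 23 (2019).
\bibitem[BL]{BL} M. Biskup, O. Louidor, \emph{Extreme local extrema of two-dimensional discrete Gaussian free field}, Comm. Math. Phys. 345 (2016).
\bibitem[BDHK]{BDHK} P. Bourgade, G. Dubach, L. Hartung, A. Keles, \emph{Fisher--Hartwig asymptotics for non-Hermitian random matrices}, arXiv:2512.09123.
\bibitem[CFG]{CFG} Y. Cai, X. Fang, F. Guo, \emph{Critical characteristic-polynomial chaos for complex iid matrices}, arXiv:2611.01794.
\bibitem[CMN]{CMN} R. Chhaibi, T. Madaule, J. Najnudel, \emph{On the maximum of the C$\beta$E field}, Duke Math. J. 167 (2018).
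\bibitem[CL1]{CL1} G. Cipolloni, B. Landon, \emph{Maximum of the characteristic polynomial of i.i.d.\ matrices}, Comm. Pure Appl. Math. 78 (2025).
\bibitem[CL2]{CL2} G. Cipolloni, B. Landon, \emph{Gaussian multiplicative chaos for i.i.d.\ matrices}, arXiv:2605.29962.
\bibitem[DRZ]{DRZ} J. Ding, R. Roy, O. Zeitouni, \emph{Convergence of the centered maximum of log-correlated Gaussian fields}, Ann. Probab. 45 (2017). Numbering as in arXiv:1503.04588.
\bibitem[FHK]{FHK} Y. Fyodorov, G. Hiary, J. Keating, \emph{Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function}, Phys. Rev. Lett. 108 (2012).
\bibitem[GG]{GG} S. Ghirlanda, F. Guerra, \emph{General properties of overlap probability distributions in disordered spin systems}, J. Phys. A 31 (1998).
\bibitem[Lam]{Lam} G. Lambert, \emph{Maximum of the characteristic polynomial of the Ginibre ensemble}, Comm. Math. Phys. 378 (2020).
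\bibitem[LLZ]{LLZ} G. Lambert, T. Lebl\'e, O. Zeitouni, \emph{Law of large numbers for the maximum of the two-dimensional Coulomb gas potential}, arXiv:2303.09912.
\bibitem[LS]{LS} T. Lebl\'e, S. Serfaty, \emph{Fluctuations of two dimensional Coulomb gases}, Geom. Funct. Anal. 28 (2018).
\bibitem[PZ]{PZ} E. Paquette, O. Zeitouni, \emph{The extremal landscape for the C$\beta$E ensemble}, arXiv:2209.06743.
\bibitem[Pei]{Pei} L. Peilen, \emph{On the maximum of the potential of a general two-dimensional Coulomb gas}, arXiv:2403.00670.
\bibitem[Ser]{Ser} S. Serfaty, \emph{Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature}, arXiv:2003.11704.
\bibitem[Tho]{Tho} E. Thoma, \emph{A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits}, arXiv:2501.02733.
\end{thebibliography}

\end{document}
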